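\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{condition}{Condition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Compound Poisson Approximation\\ Uniformly over Convex Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the inequalities of Arak and Zaitsev for accompanying compound
Poisson laws and successive convolutions to arbitrary convex sets in $\R^d$,
which solves a problem of G\"otze and Zaitsev. The error is $O(1/n)$ for $n$
i.i.d.\ summands with a nonnegative characteristic function, and $O(p)$ for
independent summands that are nonzero with probability at most $p$. The
constants do not depend on the distributions and are polynomial in $d$, and no
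dimension-free bound exists. Kolmogorov's second uniform limit theorem for
convex sets follows. The proof keeps a few extreme summands exactly and shows
that the sum of the others can be described by a bounded number of bits.

\medskip
\textbf{AMS 2020 subject classification:} 60F05, 60E07, 60E15

\textbf{Key words and phrases:} Accompanying laws, convex sets, rates of
convergence
\end{abstract}

\section{Introduction}

Let $S_n=\sum_{i=1}^nX_i$, where the $X_i$ are independent copies of a random
vector $X$ in $\R^d$ with law $F$. Products and powers of measures are
convolutions, so $S_n$ has law $F^n$. Replacing $n$ by an independent Poisson
variable of mean $n$ gives the accompanying law $e(nF)$, where
$e(\nu)=e^{-\nu(\R^d)}\sum_{k\ge0}\nu^k/k!$. This replacement can be very
accurate without any moment assumption. For $d=1$ and $F$ with a nonnegative
characteristic function, Arak (1980) proves that
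\begin{equation}
\sup_K|F^n(K)-e(nF)(K)|\le C/n, \label{arak}
\end{equation}
where $K$ ranges over intervals and $C$ is an absolute constant. For
independent summands with laws $F_i$, each nonzero with probability at most
$p$, Zaitsev (1983) proves that
\begin{equation}
\sup_K\Bigl|\Bigl(\prod_{i=1}^nF_i\Bigr)(K)
-\Bigl(\prod_{i=1}^ne(F_i)\Bigr)(K)\Bigr|\le Cp. \label{rare}
\end{equation}
Zaitsev (1988, 1989a, 1989b) extends these inequalities, and companion bounds
for $F^n-F^{n+k}$, to orthants in $\R^d$. G\"otze and Zaitsev (2018, 2021)
extend them to polyhedra. Their constants depend on the number of faces, so the
results do not cover even a disc, and G\"otze and Zaitsev (2021) end with the
problem of passing to arbitrary convex sets. This paper solves that problem.

One step of our proof resembles a device of M\"uller (2018). To refine the central limit theorem
under Pareto-like tails, he treats the few largest summands individually,
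replaces the sum of the truncated ones by a coarse approximation, and uses the
smoothness of one part of the sum to make errors in the other part uniformly
small. (Splittings of this kind go back to Kolmogorov (1956) and to
Cs\"org\H{o}, Haeusler and Mason (1988).) For arbitrary $F$ neither part need
have a limit law, and the norm is the wrong measure of size: a short vector
matters if it leaves a lattice that carries the other summands. So we measure
size by a function $N$ adapted to $F$, and write
\begin{equation}
S_n=\sum_{i=1}^nX_i\mathbf 1[N(X_i)\le\tfrac12]
+\sum_{i=1}^nX_i\mathbf 1[N(X_i)>\tfrac12]. \label{split}
\end{equation}

In outline, the argument for symmetric $F$ is as follows. Given an integer $l$,
we find a parallelepiped $B$ such that blurring $S_n$ by $B$ changes the
probability of any convex set by at most $4^{-l}$. We then construct $N$ so
that the expected number of terms in the second sum of (\ref{split}), and the
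expected number of bits that locate the first sum up to $B$, are bounded by a
polynomial in $d$ and $l$, whatever $n$ is. This information is shared among
$n$ summands. Shifting the blurred sum by the difference of two summands
therefore moves its law by $O(n^{-1/2})$ in Hellinger distance, in mean square.
With $E_y$ the point mass at $y$, $E=E_0$ and $\Delta_y=E_y-E$, symmetry gives
\begin{equation}
F-E=-\tfrac12\EE[\Delta_X\Delta_{-X}], \label{second}
\end{equation}
and likewise for $F^2$. Two shifts thus produce the rate $1/n$, and summing
over $l$ removes the blur without a logarithmic loss.

Theorems 1 and 2 below establish (\ref{arak}), (\ref{rare}) and the companion
bounds for all convex sets. The closest earlier result for this class that we
know of is due to Zaitsev (2023), who bounds the distance between $F^n$ and
$F^{n+1}$ by $c(F)n^{-1/2}$ unless $F$ lives on a hyperplane that misses the
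origin. \v{C}ekanavi\v{c}ius and Jokubauskien\.e (2026) treat symmetric lattice
laws, also with bounds that depend on $F$. The bounds here have the optimal
orders in $n$ and $p$ and are uniform in the distributions. The proof shares
with Arak's method the principle that a concentrated sum has additive
structure, but it does not use his triangular functions.

Section 2 states the results and discusses the role of the dimension. The
proofs are in Section 3.

\section{Assumptions and Main Results}

The two conditions below are the settings of Arak and Zaitsev (1988). We write
$\hat F$ for the characteristic function of $F$.

\begin{condition}
$F$ is a symmetric law on $\R^d$, and $\hat F\ge-1+\alpha$ on $\R^d$ for some
$0\le\alpha\le1$.
\end{condition}

\begin{condition}
For $i=1,\dots,n$, $F_i=(1-p_i)U_i+p_iV_i$ with $0\le p_i\le p\le1$, where
$V_i$ is any law on $\R^d$ and $U_i$ is a mean-zero law on $\{|x|\le\tau\}$.
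\end{condition}

Every symmetric law satisfies Condition 1 with $\alpha=0$. One may take
$\alpha=1$ for the difference of two i.i.d.\ vectors and for mixtures of
centered normal laws, and $\alpha=2a$ for a symmetric law with an atom of mass
$a\le1/2$ at the origin. Condition 2 is the quantitative form of asymptotic
negligibility introduced by Kolmogorov (1956). For $\tau=0$ it describes the
total loss from independent rare events.

For a finite signed measure $\mu$, let $\|\mu\|_c=\sup_K|\mu(K)|$ with the
supremum over convex Borel sets. Let $K^\lambda$ be the open
$\lambda$-neighborhood of $K$. The letter $C$ stands for absolute constants,
and $C_j$, $C_d$ for constants that depend only on their subscript. All may
change from line to line.

\begin{theorem}
Under Condition 1, for all integers $n,j\ge1$,

(a) for every $\alpha$, $\|(F^2-E)^jF^n\|_c\le C_j(d^6/n)^j$,
\[
\|F^{n+1}-F^n\|_c\le Cd^3n^{-1/2}\quad\text{and}\quad
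\|F^n-e(nF)\|_c\le Cd^6n^{-1/2};
\]

(b) for $\alpha>0$,
\[
\|(F-E)^jF^n\|_c\le C_j\Bigl(\frac{d^6}{\alpha n}\Bigr)^j
\quad\text{and}\quad
\|F^n-e(nF)\|_c\le\frac{Cd^{12}}{\alpha^2n};
\]

(c) there is $C_d$ such that $n\alpha\ge C_d\log^2n$ implies
\[
\|F^{n+1}-F^n\|_c+\|F^n-e(nF)\|_c\le C_d/n.
\]
\end{theorem}

\begin{theorem}
Under Condition 2, with $P=\prod_{i=1}^nF_i$ and $D=\prod_{i=1}^ne(F_i)$,

(a) for $\tau=0$, $\|P-D\|_c\le Cd^6p$;

(b) for $\tau>0$, all $\lambda>0$ and all convex Borel sets $K$,
\[
\max\{P(K)-D(K^\lambda),\,D(K)-P(K^\lambda)\}
\le C_d\bigl(p+e^{-\lambda/(C_d\tau)}\bigr).
\]
\end{theorem}

\emph{Remarks.}

1. Theorems 1 and 2(a) are the versions for convex sets of Theorems 1--3 of
G\"otze and Zaitsev (2021). The version of their Theorem 5, on random sums,
follows by the triangle inequality and averaging over the number of summands.
Their remaining Theorem 4, whose constant depends on $F$, is the one treated by
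Zaitsev (2023). The orders $n^{-1/2}$, $n^{-1}$ and $p$ cannot be improved even
for $d=1$; see Arak and Zaitsev (1988). For differences of higher order on the
line, see \v{C}ekanavi\v{c}ius (2016).

2. The results also add to what is known for polyhedra. A polyhedron with $m$
faces, in a space of any dimension, is the preimage of a convex subset of
$\R^m$ under a linear map. So Theorem 1(a),(b) and Theorem 2(a) replace the
unspecified constants $c(m)$ by powers of $m$. Moreover, Theorem 1(c) gives for
every $\alpha$ the bound
\[
C_d\bigl(n^{-1}+\exp(-n\alpha+C_d\log^2n)\bigr),
\]
whereas Theorem 1 of G\"otze and Zaitsev (2021) has $\log^3n$ in the exponent.

3. Theorem 2(b) is Kolmogorov's second uniform limit theorem. Zaitsev (1989a)
proves it for orthants, and G\"otze, Zaitsev and Zaporozhets (2019) prove it
for polyhedra. Zaitsev's bound for general Borel sets contains the additional
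term $\sum_ip_i^2$, which need not be small when $p$ is.

4. The constants must grow with $d$, so there is no extension to convex sets in
Hilbert space. Let $e_1,\dots,e_d$ be the standard basis, let $F_0$ be uniform
on $\{\pm e_a\}$, and put $F=F_0^2$, so that $\alpha=1$. For
$K=\{|x|_1\le2n\}$ we have $F^n(K)=1$. For $k>n$ we have $F^k(K)\le2k^2/d$,
because two of the $2k$ steps must use the same axis. With $d=40n^2$ this gives
$F^{n+1}(K)\le1/5$ and $e(nF)(K)\le3/5+o(1)$. In Theorem 2(a), take $n=d$,
$V_i=E_{e_i}$, $p_i=p=d^{-1/2}$ and $K=[0,1]^d$. Then $P(K)=1$ and
$D(K)=(e^{-p}(1+p))^d\le e^{-1/4}$. The best constants in (\ref{arak}) and
(\ref{rare}) are thus at least of order $d^{1/2}$. We do not determine their
exact order.

\section{Proofs}

A \emph{box} is a set $\{x:|\ip{u_a}{x}|\le1,\ a=1,\dots,d\}$, where
$u_1,\dots,u_d$ is a basis. Write $h_B(u)=\sup_{x\in B}\ip ux$, and $\|\mu\|$
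for the total variation norm, so that $\|\mu\nu\|_c\le\|\mu\|_c\|\nu\|$.

We use two facts from Vapnik--Chervonenkis theory (Devroye, Gy\"orfi and Lugosi
(1996), Chapters 12 and 13). For fixed $y_1,\dots,y_M\in\R^d$, the sign vector
$(\operatorname{sgn}\ip u{y_i})_{i\le M}$, with $\operatorname{sgn}0=1$, takes
at most $(M+1)^d$ values as $u$ varies. And the empirical measure $Q_M$ of $M$
independent draws from a law $Q$ satisfies
\begin{equation}
\PP\bigl(\sup_A|Q_M(A)-Q(A)|>t\bigr)\le8(M+1)^{d+1}e^{-Mt^2/32}, \label{vc}
\end{equation}
where $A$ ranges over open half-spaces.

By inner regularity, compact convex sets suffice in the definition of
$\|\cdot\|_c$. Up to the proof of Theorem 2(b), $K$ denotes a nonempty set of
this kind. All but countably many neighborhoods of $K$ are continuity sets of a
given law. Hence a bound on $\|\cdot\|_c$ for a fixed linear combination of
laws is preserved under weak limits of these laws.

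For a law $P$ and a box $B$, put $\beta(P,B)=\sup_KP(\partial K+B)$. The set
$\partial K+B$ is the difference of the nested convex sets $K+B$ and
$\{x:x+B\subset\operatorname{int}K\}$. So for any law $Q$,
\begin{equation}
\beta(PQ,B)\le\beta(P,B)\le\beta(Q,B)+2\|P-Q\|_c. \label{beta}
\end{equation}
Let $\kappa$ be a law on $B/2$. Then
\begin{equation}
(\mu(E-\kappa))(K)=\int g\,d\mu\quad\text{with}\quad
|g|\le\mathbf 1_{\partial K+B}, \label{layer}
\end{equation}
namely $g(x)=\mathbf 1_K(x)-\kappa(K-x)$. Also
\begin{equation}
\|P-Q\|_c\le\|(P-Q)\kappa\|_c+\beta(Q,B). \label{smooth}
\end{equation}
Indeed, $P(K)\le(P\kappa)(K+B/2)$ and $(Q\kappa)(K+B/2)\le Q(K+B)$, and the
reverse bound uses $\{x:x+B/2\subset K\}$ in the same way.

For a law $P$ with density $f$, let
$H(y;P)=\|\sqrt{f(\cdot-y)}-\sqrt f\|_{L^2}$ be the Hellinger distance between
$E_yP$ and $P$. It is even and continuous in $y$, and
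$\|\Delta_yP\|\le2H(y;P)$. Its square is convex and translation invariant in
$P$, so convolving $P$ with a law does not increase it. By Plancherel's
theorem, $H(y;P)^2=2\int(1-\cos\ip ty)\,\omega(dt)$ for a law $\omega$ that
depends only on $P$. Under Condition 1, $\alpha(1-\hat F)\le1-\hat F^2$, so for
independent $X,X'$ with law $F$,
\begin{equation}
\alpha\,\EE H(X;P)^2\le\EE H(X-X';P)^2. \label{gap}
\end{equation}

We begin with five lemmas. Part (b) of the first applies the argument of Kane
(2014) for unions of unate functions.

\begin{lemma}\label{geo}
(a) Let $Y$ have a density and let $0<\gamma<1$. There is a box $A$, defined by
a basis $u_1,\dots,u_d$, such that $\PP(|\ip{u_a}Y|\le1)\ge\gamma$ for all $a$
and $\PP(|\ip uY|\le h_A(u)/(2d))<\gamma$ for all $u\ne0$.

(b) Let $x(\eps)=c+\frac12\sum_{i=1}^M\eps_iy_i$ with $c,y_i\in\R^d$. At most
$2^M(2M(d+1)\log(M+1))^{1/2}$ edges of the cube $\{\pm1\}^M$ have exactly one
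endpoint $\eps$ with $x(\eps)\in K$.
\end{lemma}

\begin{proof}
(a) The set $T=\{u:\PP(|\ip uY|\le1)\ge\gamma\}$ contains a neighborhood of
zero. By Fatou's lemma it is closed, and it is bounded because hyperplanes have
probability zero. Choose $u_1,\dots,u_d\in T$ with maximal absolute
determinant. By Cramer's rule, every $u=\sum_ac_au_a\in T$ has $|c_a|\le1$, so
$h_A(u)=\sum_a|c_a|\le d$. Thus $2du/h_A(u)\notin T$ for every $u\ne0$.

(b) List the sign vectors $(\operatorname{sgn}\ip u{y_i})_i$ as
$\sigma_1,\dots,\sigma_R$. Let $f_t(\eps)=1$ if $\ip u{x(\eps)}>h_K(u)$ for
some $u$ with sign vector $\sigma_t$, and $f_t(\eps)=0$ otherwise. Put $g_0=0$
and $g_t=\max_{s\le t}f_s$, so that $g_R(\eps)=\mathbf 1[x(\eps)\notin K]$.

Fix $t$. Label the endpoints of an edge in direction $i$ so that
$\eps_i^\pm=\pm\sigma_{t,i}$, and write $\nabla g=g(\eps^+)-g(\eps^-)$. Then
\[
|\nabla g_t|-|\nabla g_{t-1}|\le\nabla(g_t-g_{t-1}).
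\]
For if $f_t(\eps^+)=0$, then $f_t(\eps^-)=0$ and both sides vanish, while
otherwise $g_t(\eps^+)=1$ and $|\nabla g_t|=\nabla g_t$. Summing over edges and
over $t$ bounds the number in question by
\[
\sum_t\sum_\eps(g_t-g_{t-1})(\eps)\ip{\sigma_t}\eps
\le\sum_\eps\max_t\ip{\sigma_t}\eps_+\le2^M(2M\log(R+1))^{1/2},
\]
by the sub-Gaussian maximal inequality. Finally, $R+1\le(M+1)^{d+1}$.
\end{proof}

The next lemma constructs $B$ and $N$. It holds for two choices of parameters,
\begin{align*}
\text{(I)}\quad&M=\lceil Cd^3l^3\log(2d)\rceil,&&\Lambda=Cdl^2\log(2d),\\
\text{(II)}\quad&M=\lceil C_d\rceil,&&\Lambda=C_dl,
\end{align*}
with suitable constants, large enough that $\Lambda\ge d$. Under (I),
\begin{equation}
M\Lambda^2\le Cd^6l^7. \label{poly}
\end{equation}
Choice (II) is needed only for Theorem 1(c). The conditioning on cells in Step
1 is modeled on the component measures of Hochman (2014). The decoupling in
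Step 3 follows an idea of Fox, Kwan and Spink (2023). Step 4 is the level set
argument of Hal\'asz (1977), as used by Nguyen and Vu (2011).

\begin{lemma}\label{scale}
Let $G$ be a law with a density such that $|\hat G|^2\le e^{-\psi}$, where
$\psi(t)=\int(1-\cos\ip ty)\,\mu(dy)$ for a finite measure $\mu$. For every
integer $l\ge1$, and either choice of $(M,\Lambda)$, there are a box $B$ and a
set $\Theta$ of finite positive volume $|\Theta|$ such that, with
\[
N(y)=\Bigl(\frac1{|\Theta|}\int_\Theta|e^{\mathrm i\ip ty}-1|^2\,dt\Bigr)^{1/2},
\]

(a) $\beta(G^M,B)\le4^{-l}$;

(b) $\int N^2\,d\mu\le\Lambda$;

(c) $\{N\le1\}$ is covered by at most $e^\Lambda$ translates of $B$.
\end{lemma}

\begin{proof}
The statement is invariant under invertible linear changes of coordinates.

\emph{Step 1: the box under (I).} Let $\theta=1/(2dl)$. If the constant in $M$
is large, then $M\theta^2$ exceeds any prescribed multiple of $l+d\log(M+1)$,
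so we may assume
\begin{equation}
\frac{4(2M(d+1)\log(M+1))^{1/2}}{\theta M}\le\frac1{16},\qquad
8(M+1)^{d+1}e^{-M\theta^2/512}\le16^{-l}. \label{M}
\end{equation}
We define countable partitions $\mathcal P_k$ and boxes $B_k$ recursively,
starting from $\mathcal P_0=\{\R^d\}$. In round $k$, let $Z$ have law $G$, and
let $Z'$ be a conditionally independent copy of $Z$ given its cell in
$\mathcal P_{k-1}$. Then $Y=Z-Z'$ is symmetric and has a density. Lemma
\ref{geo}(a) with $\gamma=1-\theta$ gives a box $A_k$ such that, with
$B_k=A_k/(4d)$,
\begin{equation}
\PP(Y\notin A_k)\le d\theta,\qquad
\PP(\ip uY<-2h_{B_k}(u))>\theta/2\quad\text{for all }u\ne0. \label{round}
\end{equation}
Let $\mathcal P_k$ be the common refinement of $\mathcal P_{k-1}$ and a lattice
tiling by half-open translates of $B_k/(4M)$. In a round $k\ge2$ we have
$Y\in B_{k-1}/(2M)$, so (\ref{round}) implies $B_k\subset B_{k-1}/2$.

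Fix $K$, and put $b_0=1$ and $b_k=G^M(\partial K+B_k)$. Let $(Z_i,Z_i',Y_i)$,
$i\le M$, be independent copies of the triple of round $k$. Let $\eps$ be
uniform on $\{\pm1\}^M$ and independent of them. Then
\begin{equation}
x(\eps)=\tfrac12\sum_{i=1}^M(Z_i+Z_i')+\tfrac12\sum_{i=1}^M\eps_iY_i
\label{cube}
\end{equation}
has law $G^M$. Call $\eps$ regular if, for every $u\ne0$, at least $\theta M/4$
indices satisfy $\eps_i\ip u{Y_i}<-2h_{B_k}(u)$. The $\eps_iY_i$ are
independent copies of $Y$, so by (\ref{vc}), (\ref{M}) and (\ref{round}),
$\eps$ is regular with probability at least $1-16^{-l}$.

Suppose $\eps$ is regular and $x(\eps)\in z+B_k$ with $z\in\partial K$. An
outer normal $u$ of $K$ at $z$ satisfies
$\ip u{x(\eps)}\ge h_K(u)-h_{B_k}(u)$. So at least $\theta M/4$ neighbors of
$\eps$ are mapped outside $K+B_k$, while $x(\eps)\in K+B_k$. By Lemma
\ref{geo}(b) and (\ref{M}), such $\eps$ make up at most $1/16$ of the cube, for
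any values of the $Z_i,Z_i'$.

The event that some vertex is mapped into $\partial K+B_k$ has probability at
most $b_{k-1}$. This is trivial for $k=1$. For $k\ge2$, the images of any two
vertices differ by an element of $B_{k-1}/2$, so on this event all of them lie
in $\partial K+B_{k-1}$. Hence $b_k\le b_{k-1}/16+16^{-l}$, which gives
$b_l\le3\cdot16^{-l}\le4^{-l}$. Thus (a) holds with $B=B_l$.

\emph{Step 2: the set $\Theta$ under (I).} By the first part of (\ref{round})
and conditional independence, we can assign a point $z_Q$ to each cell
$Q\in\mathcal P_{k-1}$ so that $\sum_QG(Q\setminus(z_Q+A_k))\le d\theta$. Call
$\R^d$ good. Call a cell of $\mathcal P_k$ good if it lies in a good cell
$Q\in\mathcal P_{k-1}$ and meets $z_Q+A_k$. A translate of $A_k$ meets at most
$(17dM)^d$ tiles. So $\mathcal P_l$ has at most $(17dM)^{dl}$ good cells, and
their total mass is at least $1-ld\theta=1/2$. By the Cauchy--Schwarz
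inequality, two independent draws from $G$ fall in the same cell with
probability at least $e^{-s}$, where $s=dl\log(17dM)+\log4$. Their difference
$Y^*$ then lies in $B$.

Choose coordinates with $B=[-1,1]^d$. Since
$\int_{-1}^1(1-|t|)e^{\mathrm ity}\,dt$ is nonnegative, and at least $0.9$ for
$|y|\le1$,
\begin{equation}
\int_{[-1,1]^d}e^{-\psi(t)}\,dt\ge0.9^d\,\PP(Y^*\in[-1,1]^d)\ge0.9^de^{-s}.
\label{fejer}
\end{equation}
Therefore $\Theta=\{t\in[-1,1]^d:\psi(t)\le s+2d\}$ has volume at least
$(0.9^d-2^de^{-2d})e^{-s}\ge e^{-s-d}$. Note that $s\le Cdl^2\log(2d)$.

\emph{Step 3: the box and $\Theta$ under (II).} Choose $M$ with
$2^M>(M+1)^{2d}$, and let $\gamma=4^{-l2^M}/(dM^d)$. Now let all $Z_i,Z_i'$ be
independent with law $G$, and $Y_i=Z_i-Z_i'$. Apply Lemma \ref{geo}(a) to
$Y_1$, choose coordinates with $A=[-1,1]^d$, and put $B=A/(4d^3)$. By $M$
applications of the Cauchy--Schwarz inequality, all $2^M$ points (\ref{cube})
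lie in $\partial K+B$ with probability at least $(G^M(\partial K+B))^{2^M}$.

On this event, as in Step 1, every $\eps$ has a unit vector $u$ with
$\eps_i\ip u{Y_i}\ge-2h_B(u)\ge-1/(2d^2)$ for all $i$. For one of these $u$, at
least $d$ indices satisfy $|\ip u{Y_i}|\le1/(2d^2)$. Otherwise every $\eps$
would differ in fewer than $d$ places from one of at most $(M+1)^d$ sign
vectors, contrary to the choice of $M$. The square matrix formed by $d$ such
vectors has a singular value of at most $1/(2d^{3/2})$. So one of the vectors
is within distance $1/(2d)$ of the span of the other $d-1$. For given indices
this has probability at most $\gamma$: condition on the other vectors and apply
Lemma \ref{geo}(a) to a unit normal of their span. Hence
$(G^M(\partial K+B))^{2^M}\le dM^d\gamma$, which is (a).

The argument of (\ref{fejer}) in dimension one shows that
$\Theta_a=\{t\in[-1,1]:\psi(te_a)\le\log(1/\gamma)+2\}$ has length at least
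$\gamma/e$. Put $\Theta=\prod_a\Theta_a$. Since $\sqrt\psi$ is subadditive,
$\psi\le d^2(\log(1/\gamma)+2)\le C_dl$ on $\Theta$. Also
$|\Theta|\ge e^{-C_dl}$.

\emph{Step 4: parts (b) and (c).} Part (b) follows from
$\int N^2d\mu=2|\Theta|^{-1}\int_\Theta\psi$. For (c), note that $N$ is
subadditive and $N(y)\le|y|_1$, and that in both cases $B\supset[-r,r]^d$ for
$r=1/(5d^3)$. Take points of $\{N\le1\}$ whose mutual distances exceed $r$ in
the maximum norm. The cubes of side $r$ centered at them are disjoint, and
$N\le1.1$ on these cubes. There the Fourier transform of
$\mathbf 1_\Theta/|\Theta|$ has real part $1-N^2/2>1/3$. By Plancherel's
theorem there are at most $9(2\pi/r)^d/|\Theta|\le e^\Lambda$ points. A maximal
set of such points yields the covering.
\end{proof}

The following lemma carries out the split (\ref{split}). The passage from
entropy to Hellinger distance is familiar from random walks; see Benjamini,
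Duminil-Copin, Kozma and Yadin (2015).

\begin{lemma}\label{info}
Let $B,N,\Lambda$ be as in Lemma \ref{scale}, let $m\ge1$ be an integer, and
let $\kappa$ be uniform on $B/(2m)$. For all $y_1,\dots,y_k\in\R^d$,
\[
\sum_{i=1}^kH\Bigl(y_i;\kappa\prod_{a\ne i}\frac{E+E_{y_a}}2\Bigr)^2
\le C(\Lambda+d\log m)\Bigl(1+\sum_{i=1}^kN(y_i)^2\Bigr).
\]
\end{lemma}

\begin{proof}
Let $W=\frac12\sum_i\eps_iy_i+Z$, with independent uniform signs $\eps_i$ and
an independent $Z$ of law $\kappa$. The $i$th term on the left is the squared
Hellinger distance between the two conditional laws of $W$ given $\eps_i$.
Relative entropy dominates squared Hellinger distance, so by the triangle
inequality this term is at most $4I(\eps_i;W)$, where $I$ is mutual
information. Since the signs are independent,
\[
\sum_iI(\eps_i;W)\le I(\eps;W)=\operatorname{Ent}(W)-\operatorname{Ent}(Z),
\]
with $\operatorname{Ent}$ the differential entropy.

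Let $s=\sum_iN(y_i)^2$, and call $y_i$ extreme if $N(y_i)>1/2$. There are at
most $4s$ extreme vectors. Add up the other $\eps_iy_i$ one at a time, and
reset the running sum to zero whenever its $N$-value exceeds $1/2$. Let $r$ be
the number of resets. From $1-\cos a\cos b\le(1-\cos a)+(1-\cos b)$ we get
\[
\EE N(z+\eps_iy_i)^2\le N(z)^2+N(y_i)^2\quad\text{for all }z.
\]
Each reset lowers the value of $N^2$ by more than $1/4$, so $\EE r\le4s$. By
subadditivity of $N$, the sum of the non-extreme terms is a sum of $r+1$
elements of $\{N\le1\}$.

Let $\zeta$ consist of $r$ and the signs of the extreme vectors. Comparing the
law of $r$ with the weights $2^{-r-1}$ shows that $\zeta$ has entropy at most
$(8s+1)\log2$. Put $B'=B/(2m)$ and $\Lambda'=\Lambda+d\log(2m)$. By Lemma
\ref{scale}(c), $\{N\le1\}$ is covered by $e^{\Lambda'}$ translates of $B'$. So
given $\zeta$, $W$ lies in a fixed union of at most $e^{(r+1)\Lambda'}$
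translates of $(r+2)B'$. The entropy of a law is at most the logarithm of the
volume of a set that carries it, and $\operatorname{Ent}(Z)=\log|B'|$.
Therefore
\begin{align*}
\operatorname{Ent}(W)-\operatorname{Ent}(Z)
&\le(8s+1)\log2+\EE[(r+1)\Lambda'+d\log(r+2)]\\
&\le C(\Lambda+d\log m)(1+s).\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{levels}
Let $B_1,\dots,B_L$ be boxes, and let $\kappa_l$ be uniform on $B_l/(2j)$. Let
$P=\EE[P_0P_1\cdots P_j]$, where the random tuple of laws $(P_0,\dots,P_j)$
takes finitely many values. With $\beta_0=1$ and $\beta_l=\beta(P,B_l)$, for
all $y_1,\dots,y_j$,
\[
\|\Delta_{y_1}\cdots\Delta_{y_j}P\kappa_L^j\|_c\le2^j\sum_{l=1}^L
\beta_{l-1}^{1/2}\Bigl(\EE\prod_{a=1}^jH(y_a;P_a\kappa_l)^2\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Put $\mu=\Delta_{y_1}\cdots\Delta_{y_j}P$ and $\lambda_l=\kappa_l^j$, which is
a law on $B_l/2$. The identity
$\lambda_L=\lambda_1\cdots\lambda_L
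+\sum_{l=2}^L(E-\lambda_{l-1})\lambda_l\cdots\lambda_L$ gives
\[
\|\mu\lambda_L\|_c\le\|\mu\lambda_1\|_c
+\sum_{l=2}^L\|\mu\lambda_l(E-\lambda_{l-1})\|_c.
\]
By (\ref{layer}), it suffices to bound $\int g\,d(\mu\lambda_l)$, where
$|g|\le1$ if $l=1$ and $|g|\le\mathbf 1_{\partial K+B_{l-1}}$ if $l\ge2$.

Let $Q_0=P_0$ and $Q_a=\frac12(E+E_{y_a})P_a\kappa_l$ for $a\ge1$. The measure
$\Delta_{y_a}P_a\kappa_l$ has a density $\sigma_a$ with respect to $Q_a$. Since
$(v-w)^2\le2(v+w)(\sqrt v-\sqrt w)^2$ for $v,w\ge0$, we have
$\int\sigma_a^2\,dQ_a\le4H(y_a;P_a\kappa_l)^2$. Given the tuple, let
$W_0,\dots,W_j$ be independent with laws $Q_0,\dots,Q_j$, and let $W$ be their
sum. Then
\[
\Bigl(\int g\,d(\mu\lambda_l)\Bigr)^2
=\Bigl(\EE\Bigl[g(W)\prod_{a=1}^j\sigma_a(W_a)\Bigr]\Bigr)^2
\le\EE g(W)^2\cdot4^j\,\EE\prod_{a=1}^jH(y_a;P_a\kappa_l)^2.
\]
The unconditional law of $W$ is the convolution of $P$ with another law, so
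$\EE g(W)^2\le\beta_{l-1}$ by (\ref{beta}).
\end{proof}

\begin{lemma}\label{iid}
Let $F$ have a density, let $X,X'$ be independent with law $F$, and let
$n,j\ge1$. There is an even continuous function $\eta\ge0$ such that
$\EE\eta(X-X')^2\le C_jd^6/n$ and
\[
\|\Delta_{y_1}\cdots\Delta_{y_j}F^n\|_c\le\eta(y_1)\cdots\eta(y_j)
\quad\text{for all }y_1,\dots,y_j.
\]
Under Condition 1 with $\alpha>0$, also $\EE\eta(X)^2\le C_jd^6/(\alpha n)$.
\end{lemma}

\begin{proof}
First fix $l$ and either choice of $(M,\Lambda)$, with $M\le n$. Let
$k=\lfloor n/M\rfloor$. Since $|\hat F|^{2k}\le\exp(-k(1-|\hat F|^2))$, Lemma
\ref{scale} applies to $G=F^k$, with $\mu$ equal to $k$ times the law of
$X-X'$. It yields a box $B_l$ and a function $N$ with
$\EE N(X-X')^2\le2M\Lambda/n$.

For an integer $m\ge1$, let $r=\lfloor n/m\rfloor$, and let $\kappa_l$ be
uniform on $B_l/(2m)$. Apply Lemma \ref{info} to $r+1$ independent copies
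$y_i=X_i-X_i'$ of $X-X'$, and take expectations. We have
$F^r=\EE\prod_{i\le r}E_{X_i'}(E+E_{y_i})/2$. So by convexity, each of the
$r+1$ terms has expectation at least $\EE H(X-X';F^r\kappa_l)^2$. Since
$r+1\ge n/m$, we obtain
\begin{equation}
\beta(F^n,B_l)\le4^{-l},\qquad
\EE H(X-X';F^r\kappa_l)^2\le\frac{C(\Lambda+d\log m)(m+M\Lambda)}n.
\label{hell}
\end{equation}

Now use choice (I) with $m=j$ and $l\le L=\lceil j\log_2(2n)\rceil$. If $M>n$
for $l=L$, then $n\le C_jd^6$, and $\eta=2$ will do. Otherwise put
\[
\eta(y)=4\Bigl(4^{-L/j}+\sum_{l=1}^L2^{-l/j}H(y;F^r\kappa_l)\Bigr).
\]
Apply Lemma \ref{levels} with $P_0=F^{n-jr}$ and $P_1=\dots=P_j=F^r$, and
remove $\kappa_L^j$ by (\ref{layer}). This gives
\[
\|\Delta_{y_1}\cdots\Delta_{y_j}F^n\|_c
\le2^j\Bigl(4^{-L}+\sum_{l=1}^L2^{1-l}\prod_{a=1}^jH(y_a;F^r\kappa_l)\Bigr)
\le\prod_{a=1}^j\eta(y_a).
\]
The moment bounds follow from (\ref{hell}), (\ref{poly}), (\ref{gap}) and
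Minkowski's inequality.
\end{proof}

\bigskip
\noindent\textbf{Proof of Theorem 1.}

Convolving $F$ with a centered normal law preserves Condition 1. Letting its
covariance tend to zero, we may assume that $F$ has a density.

Apply (\ref{second}) to $F^2$, which is the law of $X-X'$, and use Lemma
\ref{iid} with $2j$ in place of $j$. Then
\[
\|(F^2-E)^jF^n\|_c\le2^{-j}(\EE\eta(X-X')^2)^j\le C_j(d^6/n)^j,
\]
which is the first claim in (a). The same argument for $F$ itself gives the
first claim in (b).

For the second claim in (a), fix $y$, and let $K'=\{z-ty:z\in K,\ t\ge0\}$,
which is closed and convex. If $S_n\in K$ and $S_n+y\notin K$, then $S_n\in K'$
and, by convexity of $K$, $S_n+2y\notin K'$. Also $S_n+2y\in K'$ implies
$S_n\in K'$. Hence
\[
\PP(S_n\in K)-\PP(S_n+y\in K)\le\PP(S_n\in K')-\PP(S_n+2y\in K').
\]
The same holds for $S_n+y$ and $-y$ in place of $S_n$ and $y$, so
$\|\Delta_yF^n\|_c\le\|\Delta_{2y}F^n\|_c$. Write $2X=(X-X')+(X+X')$, where the
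two terms have the same law. Lemma \ref{iid} with $j=1$ yields
$\|F^{n+1}-F^n\|_c\le2\EE\eta(X-X')\le Cd^3n^{-1/2}$.

Let $\xi$ be Poisson with mean $n$, so that $e(nF)=\EE F^\xi$ and
$\PP(\xi<n/2)\le e^{-n/8}$. If $\xi\ge n/2$, the bounds already proved give
\[
\|F^\xi-F^n\|_c\le C(d^3n^{-1/2}+d^6|\xi-n|/n).
\]
Taking expectations completes (a).

Next, put $a_k=F^k(K)$ and $s=\|(F-E)^2F^{\lceil n/2\rceil}\|_c$. Then
$|a_{k+2}-2a_{k+1}+a_k|\le s$ for $k\ge n/2$. So
$|a_\xi-a_n-(\xi-n)(a_{n+1}-a_n)|$ is at most $(\xi-n)^2s$ if $\xi\ge n/2$, and
at most $n+1$ otherwise. Thus
\begin{equation}
\|F^n-e(nF)\|_c\le n\|(F-E)^2F^{\lceil n/2\rceil}\|_c+(n+1)e^{-n/8},
\label{taylor}
\end{equation}
which completes (b).

For (c) we may assume that $n$ is large in terms of $d$. Use (\ref{hell}) with
choice (II), $l=\lceil2\log_2n\rceil$ and $m=2l$. Let $R=(E-F)/2$, so that
$\|R\|\le1$. By (\ref{gap}),
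\[
\|RF^r\kappa_l\|^2\le\EE H(X;F^r\kappa_l)^2
\le\frac{C_d\log^2n}{\alpha n}\le\frac14
\]
if the constant in the hypothesis is large enough. Hence
$\|R^mF^n\kappa_l^m\|\le2^{-m}$. Removing $\kappa_l^m$ by (\ref{layer}) gives
\[
\|R^mF^n\|_c\le2^{-m}+4^{-l}\le2n^{-4}.
\]

Put $T=R-R^2=(E-F^2)/4$ and $Q=\sum_{k=0}^{m-2}R^k$. Then $\|Q\|\le m$ and
$TQ=R-R^m$, so $\|TQ\|\le2$. With $T'=T+T^2Q^2$,
\[
R-T'=R^2-(TQ)^2=R^m(R+TQ),\qquad R^2-T'^2=(R-T')(R+T').
\]
The factors $R+TQ$ and $R+T'$ have total variation norm at most $C$. So by the
first claim in (a),
\begin{align*}
\|RF^n\|_c&\le C_d(n^{-1}+m^2n^{-2}+n^{-4})\le C_dn^{-1},\\
\|R^2F^n\|_c&\le C_d(n^{-2}+m^2n^{-3}+m^4n^{-4})\le C_dn^{-2}.
\end{align*}
The first line bounds $\|F^{n+1}-F^n\|_c$. After doubling the constant in the
hypothesis, the second line also applies with $\lceil n/2\rceil$ in place of
$n$, and (\ref{taylor}) completes the proof.\qed

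\bigskip
\noindent\textbf{Proof of Theorem 2.}

(a) We may assume $0<q\le1/2$, where $q=d^6p$. Replacing $V_i$ by a mixture of
$V_i$ and $E$, we may also assume $F_i=E+p(V_i-E)$ for all $i$. Let $\Phi$ be a
nondegenerate centered normal law, and put
\[
D_k=\Phi\prod_{a\le k}F_a\prod_{a>k}e(F_a),\qquad
W_i=\Phi\prod_{a<i}F_a\prod_{a>i}e(F_a).
\]
Let $\delta=\max_k\|D_k-D_0\|_c$. It suffices to show $\delta\le Cq$, since we
can then let $\Phi$ tend to $E$.

Let $L=\lceil\log_2(1/q)\rceil$ and $\nu=p\sum_iV_i$. For each $l\le L$, apply
Lemma \ref{scale} with choice (I) to the $M$th convolution root of
$D_0=\Phi e(\nu)$, with $\mu=2\nu/M$. This gives $B_l$ and $N_l$ with
$\beta(D_0,B_l)\le4^{-l}$ and $\int N_l^2\,d\nu\le M\Lambda$. Since
$D_i=F_iW_i\ge W_i/2$, (\ref{beta}) yields
\begin{equation}
\beta(W_i,B_l)\le2(4^{-l}+2\delta). \label{boot}
\end{equation}
Let $\kappa_l$ be uniform on $B_l/4$. We have
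\[
D_{i-1}-D_i=(e(F_i)-F_i)W_i=p^2(V_i-E)^2W_i\int_0^1(1-t)\,e(tpV_i)\,dt,
\]
so by (\ref{smooth}),
\begin{equation}
\delta\le4^{-L}+\frac{p^2}2\sum_{i=1}^n\|(V_i-E)^2W_i\kappa_L^2\|_c.
\label{tele}
\end{equation}

Put $R_a=(E+V_a)/2$. Since $p\le1/2$, both $F_a$ and $e(F_a)$ dominate $pR_a$.
Assign each index independently to a set $T_1$, to a set $T_2$, or to neither,
with probabilities $p/2$, $p/2$ and $1-p$. Then $W_i=\EE[P_0P_1P_2]$, where
$P_b=\prod_{a\in T_b\setminus\{i\}}R_a$ for $b=1,2$, and $P_0$ collects $\Phi$
and the remaining mixture components. Write
\[
v_{il}(y)=\EE H\Bigl(y;\kappa_l\prod_{a\in T_1\setminus\{i\}}R_a\Bigr)^2.
\]
The quantity $H(y;P_1\kappa_l)^2$ is nonincreasing in $T_1$. Given $T_1$, the
set $T_2$ is an independent thinning of its complement, so
$\EE[H(y';P_2\kappa_l)^2\mid T_1]$ is nondecreasing in $T_1$. By Harris'
inequality,
\[
\EE[H(y;P_1\kappa_l)^2H(y';P_2\kappa_l)^2]\le v_{il}(y)\,v_{il}(y').
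\]
Now $(V_i-E)^2=\iint\Delta_y\Delta_{y'}\,V_i(dy)V_i(dy')$. So Lemma
\ref{levels}, (\ref{boot}) and Jensen's inequality give
\begin{equation}
\|(V_i-E)^2W_i\kappa_L^2\|_c
\le C\sum_{l=1}^L(2^{-l}+\delta^{1/2})\int v_{il}\,dV_i. \label{one}
\end{equation}

Let $y_a$ have law $V_a$, independently of each other and of $T_1$. The event
$i\in T_1$ is independent of $T_1\setminus\{i\}$. So by convexity, Lemma
\ref{info} with $m=2$, and (\ref{poly}),
\begin{align*}
\frac p2\sum_{i=1}^n\int v_{il}\,dV_i
&\le\EE\sum_{i\in T_1}H\Bigl(y_i;\kappa_l
\prod_{a\in T_1\setminus\{i\}}\frac{E+E_{y_a}}2\Bigr)^2\\
&\le C\Lambda\Bigl(1+\int N_l^2\,d\nu\Bigr)\le Cd^6l^7.
\end{align*}
Combined with (\ref{tele}) and (\ref{one}), this yields
$\delta\le Cq+CqL^8\delta^{1/2}$. Hence $\delta\le C(q+q^2L^{16})\le Cq$.

(b) Let $\pi(Q,Q',\lambda)$ be the supremum over Borel sets $A$ of
\[
\max\{Q(A)-Q'(A^\lambda),\,Q'(A)-Q(A^\lambda)\}.
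\]
Put $G_i=(1-p_i)E+p_iV_i$ and $J_i=(1-p_i)U_i+p_iE$. Let $G$, $J$, $G'$ and
$J'$ be the products of the $G_i$, $J_i$, $e(G_i)$ and $e(J_i)$, so that
$D=G'J'$. We use two inequalities of Zaitsev, stated in G\"otze and Zaitsev
(2020) as Lemma 2 and as the case $p=0$ of Theorem 1. Under Condition 2, for
all $\lambda>0$,
\[
\pi(P,GJ,\lambda)\le C_d(p+e^{-\lambda/(C_d\tau)}),\qquad
\pi(J,J',\lambda)\le C_de^{-\lambda/(C_d\tau)}.
\]
Convolving both laws with $G$ does not increase $\pi$, so
\[
\pi(P,GJ',\lambda)\le\pi(P,GJ,\lambda/2)+\pi(J,J',\lambda/2).
\]
By part (a), $\|GJ'-D\|_c\le\|G-G'\|_c\le Cd^6p$. Since $K$ and $K^\lambda$ are
convex, the claim follows.\qed

\section*{References}
\begin{small}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Arak, T.~V. (1980): ``On the approximation of $n$-fold convolutions of
distributions having a non-negative characteristic function with accompanying
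laws,'' \emph{Theory Probab. Appl.}, 25.
\item Arak, T.~V., and A.~Yu. Zaitsev (1988): \emph{Uniform Limit Theorems for
Sums of Independent Random Variables}, Proc. Steklov Inst. Math., 174.
\item Benjamini, I., H. Duminil-Copin, G. Kozma, and A. Yadin (2015):
``Disorder, entropy and harmonic functions,'' \emph{Ann. Probab.}, 43.
\item \v{C}ekanavi\v{c}ius, V. (2016): \emph{Approximation Methods in
Probability Theory}, Springer.
\item \v{C}ekanavi\v{c}ius, V., and S. Jokubauskien\.e (2026):
``Multidimensional compound Poisson approximations for symmetric
distributions,'' arXiv:2601.16554.
\item Cs\"org\H{o}, S., E. Haeusler, and D.~M. Mason (1988): ``A probabilistic
approach to the asymptotic distribution of sums of independent, identically
distributed random variables,'' \emph{Adv. Appl. Math.}, 9.
\item Devroye, L., L. Gy\"orfi, and G. Lugosi (1996): \emph{A Probabilistic
Theory of Pattern Recognition}, Springer.
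\item Fox, J., M. Kwan, and H. Spink (2023): ``Geometric and o-minimal
Littlewood--Offord problems,'' \emph{Ann. Probab.}, 51.
\item G\"otze, F., and A.~Yu. Zaitsev (2018): ``Estimates for the closeness of
convolutions of probability distributions on convex polyhedra,''
arXiv:1812.07473.
\item G\"otze, F., and A.~Yu. Zaitsev (2020): ``On alternative approximating
distributions in the multivariate version of Kolmogorov's second uniform limit
theorem,'' arXiv:2006.01942.
\item G\"otze, F., and A.~Yu. Zaitsev (2021): ``Convergence to
infinite-dimensional compound Poisson distributions on convex polyhedra,''
arXiv:2109.11845.
\item G\"otze, F., A.~Yu. Zaitsev, and D. Zaporozhets (2019): ``An improved
multivariate version of Kolmogorov's second uniform limit theorem,''
arXiv:1912.13296.
\item Hal\'asz, G. (1977): ``Estimates for the concentration function of
combinatorial number theory and probability,'' \emph{Period. Math. Hungar.}, 8.
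\item Hochman, M. (2014): ``On self-similar sets with overlaps and inverse
theorems for entropy,'' \emph{Ann. of Math.}, 180.
\item Kane, D.~M. (2014): ``The average sensitivity of an intersection of half
spaces,'' \emph{Res. Math. Sci.}, 1.
\item Kolmogorov, A.~N. (1956): ``Two uniform limit theorems for sums of
independent random variables,'' \emph{Theory Probab. Appl.}, 1.
\item M\"uller, U.~K. (2018): ``Refining the central limit theorem
approximation via extreme value theory,'' arXiv:1802.00762.
\item Nguyen, H., and V. Vu (2011): ``Optimal inverse Littlewood--Offord
theorems,'' \emph{Adv. Math.}, 226.
\item Zaitsev, A.~Yu. (1983): ``On the accuracy of approximation of
distributions of sums of independent random variables, which are nonzero with a
small probability, by means of accompanying laws,'' \emph{Theory Probab.
Appl.}, 28.
\item Zaitsev, A.~Yu. (1988): ``Estimates for the closeness of successive
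convolutions of multidimensional symmetric distributions,'' \emph{Probab.
Theory Related Fields}, 79.
\item Zaitsev, A.~Yu. (1989a): ``Multivariate version of the second
Kolmogorov's uniform limit theorem,'' \emph{Theory Probab. Appl.}, 34.
\item Zaitsev, A.~Yu. (1989b): ``On the approximation of convolutions of
multi-dimensional symmetric distributions by accompanying laws,'' \emph{Zap.
Nauchn. Sem. LOMI}, 177.
\item Zaitsev, A.~Yu. (2023): ``Estimates of stability with respect to the
number of summands for distributions of successive sums of independent
identically distributed vectors,'' arXiv:2310.20283.
\end{list}
\end{small}

\end{document}
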